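\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\II}{\mathrm{II}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wind}{wind}

\title[A sharp volume inequality for scalar curvature]
{A sharp volume inequality for scalar curvature and compactness
without noncollapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let a closed oriented Riemannian manifold $M$ of dimension $n\geq3$ admit
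a $1$-Lipschitz map of degree $d$ to a flat torus $\T$. We prove that
$\int_Me^{-tR}\,dV\geq|d|\Vol(\T)$ for every $t>0$, with equality only
for Riemannian coverings. A local version shows that, if $R>0$, every
$1$-Lipschitz image of $M$ in $\R^{n+1}$ encloses volume at most
$C_n\int_MR^{-1/2}\,dV$. It also shows that a lower bound for scalar
curvature and an upper bound for volume, with no other geometric
hypothesis, give $W^{1,2}$ bounds for the metric on the part of $M$ that
survives in an intrinsic flat limit. The proof stretches the metric by a
sequence of weighted minimal graphs and optimizes the weight after each
step.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

A closed manifold that maps to a torus of the same dimension with nonzero
degree has no metric of positive scalar curvature. This solution of
Geroch's problem is due to Schoen and Yau in dimensions at most seven and
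to Gromov and Lawson for spin manifolds \cite{SY79,GL}. By Lohkamp's
compactification \cite{Lohkamp}, it implies the positive mass inequality.
For recent proofs of these theorems in all dimensions, see Brendle--Wang
\cite{BW} and Bi--Zhu \cite{BZ}. We prove a sharp integral form of the
obstruction and apply it to limits of manifolds.

Dong and Song proved stability of the positive mass theorem in dimension
three \cite{DS}, and Wang and Zhang proved it in every dimension
\cite{WZ}. These theorems describe sequences that approach a rigid model.
The broader problem, raised by Gromov and Sormani \cite{Gromov,Sormani},
is to describe arbitrary sequences with scalar curvature bounded below.
Bounds on volume and diameter give an intrinsic flat limit
\cite{Wenger,SW}, but it is not clear what this limit retains of the
curvature bound. Lee, Naber, and Neumayer obtained a structure theory when
Perelman's entropy is almost Euclidean \cite{LNN}. For the preservation of
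lower bounds under weak forms of convergence, see Mazurowski--Yao
\cite{MY1,MY2}.

One difficulty is that weak convergence gives no information on sets of
small volume, whereas the classical obstructions require a curvature
inequality everywhere. An error on a small set can be removed by a
conformal change when the Sobolev constant is controlled. A lower bound
for scalar curvature gives no such control. Our first theorem weighs each
part of the manifold by its volume and involves no Sobolev constant.

Manifolds are smooth, closed, connected, oriented, and of dimension
$n\geq3$. They need not be spin. A smooth map is \emph{short} if it is
$1$-Lipschitz.

\begin{theorem}\label{thm:main}
Let $F:(M^n,g)\to\T^n$ be a short map to a flat torus. Then, for every
$t>0$,
\begin{equation}\label{eq:main}
 \int_Me^{-tR_g}\,dV_g\geq|\deg F|\,\Vol(\T^n).
\end{equation}
Equality holds for some $t>0$ if and only if $F$ is a Riemannian covering.
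\end{theorem}

At $t=0$, inequality \eqref{eq:main} is the elementary volume comparison
for short maps. As $t\to\infty$, it becomes the obstruction to positive
scalar curvature. No sign condition is imposed on $R_g$.
Theorem~\ref{thm:local} gives a local version for maps to a cube. It
combines features of Besicovitch's volume inequality \cite{Besicovitch}
and Gromov's cube inequality \cite{Gromov,BZ,Bi}. The local version has
the following consequence, in which $\wind(\Phi,y)$ is the winding number
of $\Phi$ about $y$.

\begin{theorem}\label{thm:enclosed}
If $R_g>0$, every short map $\Phi:(M^n,g)\to\R^{n+1}$ satisfies
\begin{equation}\label{eq:enclosed}
 \int_{\R^{n+1}}|\wind(\Phi,y)|\,dy\leq C_n\int_MR_g^{-1/2}\,dV_g.
\end{equation}
\end{theorem}

For smooth isometric embeddings, \eqref{eq:enclosed} follows from the
Gauss equation and the Heintze--Karcher inequality \cite{HK,Ros}. A short
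map has no Gauss equation, so Theorem~\ref{thm:enclosed} is an intrinsic
form of that inequality.

\begin{corollary}\label{cor:zero}
Let $(M_i^n,g_i)$ have uniformly bounded volume and diameter. If
$R_{g_i}>0$ and $\int R_{g_i}^{-1/2}\,dV_{g_i}\to0$, in particular if
$\min R_{g_i}\to\infty$, then $M_i$ converges to the zero space in the
intrinsic flat sense.
\end{corollary}

Two recent results are close in spirit. The Urysohn width theorem of
\cite{OAIwidth} confines the region enclosed by $\Phi$ to a neighborhood
of $\Phi(M)$ of radius $C_n(\min R_g)^{-1/2}$. However, $\Vol(M)$ does not
bound the volume of such a neighborhood. The inequality of
\cite{OAIvolume} bounds simplicial volume by an integral of scalar
curvature, but the simplicial volume of a torus is zero.

We next turn to compactness. A \emph{chart of size $C$} on $(M,g)$ is a
triple $(U,x,\varphi)$ with the following properties. The set $U\subset M$
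is open, and $x:U\to B_C\subset\R^n$ is a local diffeomorphism that is at
most $C$-to-one. The function $\varphi:M\to[0,1]$ is Lipschitz and has
compact support in $U$. In the coordinates $x$,
\[
 C^{-1}I\leq(g_{ab})\leq CI,\qquad
 \int_U\bigl(|\partial g|^2+|R_g|+|\nabla\varphi|^2\bigr)\,dV_g\leq C.
\]

\begin{theorem}\label{thm:atlas}
For $K,V,\epsilon>0$ there is $C=C(n,K,V,\epsilon)$ with the following
property. If
\[
 R_g\geq-K,\qquad \Vol(M^n,g)\leq V,
\]
then $M$ has at most $C$ charts $(U_\alpha,x_\alpha,\varphi_\alpha)$ of
size $C$ such that
\begin{equation}\label{eq:atlas}
 \left|\int_M\prod_\alpha(1-\varphi_\alpha)\,
 f_0\,df_1\wedge\dots\wedge df_n\right|\leq\epsilon
\end{equation}
for all Lipschitz functions $f_0,\dots,f_n:M\to[-1,1]$ with
$\|df_0\|_{L^2}\leq1/\epsilon$ and $|df_a|\leq1$ for $a\geq1$.
\end{theorem}

An intrinsic flat limit is determined by the limits of the integrals
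$\int f_0\,df_1\wedge\dots\wedge df_n$. Thus \eqref{eq:atlas} says that
the charts carry the whole limit, up to an error $\epsilon$. The uncovered
part need not have small volume, as is shown by products $S^2\times\T^{n-2}$
of unit volume with a small first factor.

\begin{corollary}\label{cor:compact}
Let $(M_i^n,g_i)$ satisfy the hypotheses of Theorem~\ref{thm:atlas}, with
$K,V,\epsilon$ fixed. Along a subsequence, the number of charts is
constant, and for each $\alpha$ the multivalued functions
\[
 \bigl(\varphi_{i,\alpha},\ \varphi_{i,\alpha}\,(g_i)_{ab}\bigr)
 \circ x_{i,\alpha}^{-1}
\]
converge in $L^p(\R^n)$, for every $p<\infty$, to a multivalued function
of class $W^{1,2}$.
\end{corollary}

Here multivalued functions are understood in Almgren's sense \cite{DLS},
with missing values set equal to zero. We do not prove that the charts can
be chosen injective or that the limits satisfy a scalar curvature bound,
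and we do not determine the best constant in \eqref{eq:enclosed}. The one
obstruction to positive scalar curvature that we assume is Listing's
inequality, proved without the spin condition by Wang, Wang, Xie, and Zhu
\cite{WWXZ}. In particular, we do not give an independent proof of the
qualitative torus theorem.

We now describe the argument, taking $t=1$. There is a weight $\rho$ whose
weighted scalar curvature equals $-\log\rho$, and
$\int\rho\leq\int e^{-R}$. Up to normalization, it is the minimizer for
the expander entropy of Feldman, Ilmanen, and Ni \cite{FIN}. The
Schoen--Yau identity \cite{SY81} shows that a $\rho$-minimal graph
inherits the curvature bound $-\log\rho$. The weighted area that the graph
minimizes is then exactly the integral that bounds the next optimal
weight. We can therefore stretch the metric indefinitely without
increasing the normalized weighted volume. The stretched manifolds satisfy
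a uniform Sobolev inequality by the Michael--Simon theorem, and Listing's
inequality shows that the degree is carried by the set where $\rho$ is at
least almost one. For Theorem~\ref{thm:atlas} we follow an idea of Wang
and Zhang \cite{WZ}: graph functions serve as coordinates, and a scalar
potential converts the Hessian term in the Schoen--Yau identity into an
$L^2$ estimate. To our knowledge, repeated graph deformations also occur
in the series of preprints containing \cite{OAIvolume}. We use no result
from that series.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation and records the two inequalities
that we quote. Section~\ref{sec:graphs} constructs the graphs and computes
their weighted scalar curvature. Section~\ref{sec:stretch} carries out the
iteration (Proposition~\ref{prop:stretch}). Section~\ref{sec:volume}
proves the local volume inequality and Theorem~\ref{thm:main}.
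Section~\ref{sec:enclosed} proves Theorem~\ref{thm:enclosed} and
Corollary~\ref{cor:zero}, and Section~\ref{sec:charts} proves
Theorem~\ref{thm:atlas} and Corollary~\ref{cor:compact}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weighted scalar curvature}

For a smooth positive measure $\mu=\rho\,dV_g$, write $\dv_\mu$ and
$\Delta_\mu$ for the weighted divergence and Laplacian. Perelman's
weighted scalar curvature \cite{Perelman} is
\[
 S(g,\mu):=R_g-2\Delta\log\rho-|\nabla\log\rho|^2.
\]
For $\psi>0$ it satisfies
\begin{equation}\label{eq:reweight}
 S(g,\psi^2\mu)=S(g,\mu)-4\psi^{-1}\Delta_\mu\psi.
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:ground}
\begin{aligned}
 Q_g(\phi)&:=\int_M\bigl(4|\nabla\phi|^2+R_g\phi^2\bigr)\,dV_g\\
 &=\int_M\bigl(S(g,\mu)\phi^2
 +|2\nabla\phi-\phi\nabla\log\rho|^2\bigr)\,dV_g.
\end{aligned}
\end{equation}
For a continuous function $P$ on $M$, we write \emph{$Q_g\geq P$ on
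$\Omega$} if $Q_g(\phi)\geq\int P\phi^2\,dV_g$ for all
$\phi\in C_c^\infty(\Omega)$. In particular, $Q_g\geq S(g,\mu)$ on $M$ for
every $\mu$.

\subsection{Listing's inequality}

The following strengthening of Llarull's theorem is due to Listing
\cite{Listing} for spin manifolds and is proved in general in \cite{WWXZ}.

\begin{theorem}[\cite{Listing,WWXZ}]\label{thm:listing}
If $G:(N^m,\gamma)\to S^m$, $m\geq3$, is a smooth map of nonzero degree,
then $R_\gamma\leq m(m-1)\|dG\|^2$ at some point. Here $\|dG\|$ is the
pointwise operator norm.
\end{theorem}

We need a version that allows negative curvature where the map is
constant. It follows by multiplying by a small sphere, a device used in
\cite{Gromov}.

\begin{lemma}\label{lem:obstruction}
Let $G:M^n\to S^n$ be Lipschitz and of nonzero degree, let $o\in S^n$, and
let $\kappa>0$ be a Lipschitz function on $M$. Then the form
\begin{equation}\label{eq:obstruction}
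 Q_g(\phi)+\int_M\Bigl(2\kappa^2-2|\nabla\log\kappa|^2
 -C_n\bigl(|dG|^2+\kappa^2\one_{\{G\ne o\}}\bigr)\Bigr)\phi^2\,dV_g
\end{equation}
is not positive definite, where $C_n$ is a dimensional constant.
\end{lemma}

\begin{proof}
Suppose that it is positive definite. Positivity persists under small
perturbations of the potential in $L^p$ for large $p$, so we may assume
that $\kappa$ is smooth. On $N:=M\times S^2$ put
$\gamma:=g+\kappa^{-2}g_{S^2}$. The warped product formula gives
\[
 S(\gamma,dV_g\,dV_{S^2})=R_g+2\kappa^2-2|\nabla\log\kappa|^2.
\]
Fix a smooth map $S^n\times S^2\to S^{n+2}$ of degree one that is constant
near $\{o\}\times S^2$, and let $\widehat G$ be its composition with
$G\times\mathrm{id}$. Then
$|d\widehat G|^2\leq C(|dG|^2+\kappa^2\one_{\{G\neq o\}})$. Put $m:=n+2$.
If $C_n$ is large, \eqref{eq:ground} and Fubini's theorem show that
$-4\Delta_\gamma+R_\gamma-m(m-1)|d\widehat G|^2$ is positive. This remains
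true after smoothing $\widehat G$ and increasing $4$ to $4(m-1)/(m-2)$.
If $v>0$ is the first eigenfunction of the resulting operator, the metric
$v^{4/(m-2)}\gamma$ contradicts Theorem~\ref{thm:listing}.
\end{proof}

\subsection{The Michael--Simon inequality}

Let $(M^n,g)$ be isometrically embedded in a Euclidean space, with mean
curvature vector $H$, and set
\[
 \mathcal E(\phi):=\int_M\bigl(|\nabla\phi|^2+|H|^2\phi^2\bigr)\,dV_g.
\]
The theorem of Michael and Simon \cite{MS} gives
$\|\phi\|_{2n/(n-2)}^2\leq C_n\mathcal E(\phi)$, with a constant
independent of the codimension. We use it in the following weak-type form.

\begin{lemma}\label{lem:weak}
If $b\geq0$ and $\Vol\{b>s\}\leq\theta s^{-n/2}$ for all $s>0$, then
$\int b\phi^2\,dV_g\leq C_n\theta^{2/n}\mathcal E(\phi)$.
\end{lemma}

\begin{proof}
The hypothesis gives $\int_Eb\leq C_n\theta^{2/n}\Vol(E)^{(n-2)/n}$ for
every measurable $E$. With $\phi_j:=\min\{(|\phi|-2^j)_+,2^j\}$,
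\[
 \int b\phi^2\leq\sum_{j\in\mathbb Z}4^{j+2}\int_{\{|\phi|>2^{j+1}\}}b
 \leq C_n\theta^{2/n}\sum_j\|\phi_j\|_{2n/(n-2)}^2.
\]
Now use the Sobolev inequality and
$\sum_j\mathcal E(\phi_j)\leq\mathcal E(\phi)$.
\end{proof}

\section{Weighted minimal graphs}\label{sec:graphs}

In this section we approximate a given function by one whose graph can be
used to enlarge the metric with a controlled loss of weighted scalar
curvature. Fix $(M,g,\mu)$ and write $W_u:=(1+|du|^2)^{1/2}$.

\begin{lemma}\label{lem:graph}
Let $f\in C^\infty(M)$, and let $h$ be a diffeomorphism from an open
interval onto $\R$ with $h(0)=0$ and $\inf h'>0$. There is a smooth
solution of
\begin{equation}\label{eq:graph}
 \dv_\mu(\nabla u/W_u)=h(u-f).
\end{equation}
It satisfies $\min f\leq u\leq\max f$ and minimizes
$\int\bigl(W_u+\int_0^{u-f}h\bigr)\,d\mu$.
\end{lemma}

\begin{proof}
Apply the continuity method to $\tau f$, $0\leq\tau\leq1$, starting from
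$u=0$. The linearized operator is invertible because $h'>0$. Evaluating
the equation at the extrema of $u-\tau f$ bounds $|h(u-\tau f)|$. For the
gradient estimate, put $Y:=\nabla u/W_u$. Then $\nabla Y=a\,\nabla^2u$
with $a$ positive definite, and
\[
 \langle\nabla u,\nabla\dv_\mu Y\rangle
 =\tfrac12\dv_\mu\bigl(a\nabla|du|^2\bigr)
 -\tr(\nabla^2u\,a\,\nabla^2u)-\operatorname{Ric}_\mu(\nabla u,Y),
\]
where $\operatorname{Ric}_\mu$ is the Bakry--\'Emery tensor. At a maximum
of $|du|$ this gives $h'\,(|du|^2-|du||df|)\leq C|du|$. Hence $|du|$ is
bounded, and higher estimates follow from \cite[Chapters~6 and~13]{GT}.
The last two assertions follow from the maximum principle and convexity.
\end{proof}

The first case of the next proposition is the weighted form of the
Schoen--Yau identity \cite{SY81}. The second is a variant in which the
metric changes by a bounded factor.

\begin{proposition}\label{prop:identity}
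Let $u$ solve \eqref{eq:graph}, and evaluate $h,h'$ at $u-f$. For
$0<e\leq1$ put $X:=e\nabla u/W_u$ and $\eta:=(1-|X|^2)^{1/2}$. Define a
metric $\gamma$ by $\gamma^{-1}:=g^{-1}-X\otimes X$, so that
$dV_g=\eta\,dV_\gamma$.
\begin{enumerate}
\item If $e=1$, then $\gamma=g+du\otimes du$ and
\[
 S(\gamma,\mu)\geq S(g,\mu)+|\II|_\gamma^2+|\nabla\log W_u|_\gamma^2
 +h^2-\tfrac12h'|df|^2,
\]
where $\II=\nabla^2u/W_u$ is the second fundamental form of the graph.
\item If $e^2=1/2$, then $g\leq\gamma\leq2g$,
$|\nabla\log\eta|^2\leq W_u^{-6}|\nabla^2u|^2$, and
\[
 S(\gamma,\mu)\geq S(g,\mu)+\tfrac14W_u^{-6}|\nabla^2u|^2
 -\tfrac14h'|df|^2.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The assertions are immediate in the interior of $\{du=0\}$. By continuity,
it suffices to work where $s:=|du|>0$. Locally write $g=N^2du^2+\sigma_u$
and $d\mu=du\,dm_u$, where $N=1/s$ and $\sigma_u,m_u$ are a metric and a
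measure on each level set. Let $\nu:=\nabla u/s$ and $H_\mu:=\dv_\mu\nu$.
Let $B$ be the second fundamental form of the level sets and $\nabla^T$
the tangential gradient. In this proof, primes on functions on $M$ denote
derivatives along $\nu$. The foliation formula
\[
 R_g=R_\sigma-|B|^2-(\tr B)^2-2(\tr B)'-2N^{-1}\Delta_\sigma N
\]
and the definition of $S$ give
\[
 S(g,\mu)=S(\sigma_u,m_u)-|B|^2-|\nabla^T\log N|^2-H_\mu^2-2H_\mu'.
\]
Passing to $\gamma$ leaves $\sigma_u$ and $m_u$ unchanged and replaces
$N,\nu,B,H_\mu$ by $N/\eta$, $\eta\nu$, $\eta B$, and $\eta H_\mu+\eta'$.
Put $\xi:=|X|$. Using $\xi^2+\eta^2=1$ and $\dv_\mu X=\xi'+\xi H_\mu$, we
obtain
\begin{equation}\label{eq:identity}
\begin{aligned}
 S(\gamma,\mu)-S(g,\mu)
 ={}&\xi^2|B|^2+\frac{(\xi')^2}{\eta^2}
 +|\nabla^T\log s|^2-|\nabla^T\log(s\eta)|^2\\
 &+(\dv_\mu X)^2+2X(\dv_\mu X).
\end{aligned}
\end{equation}
By \eqref{eq:graph}, the second line equals
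\[
 e^2\bigl(h^2+2h'W_u^{-1}\langle du,du-df\rangle\bigr)
 \geq e^2\bigl(h^2-\tfrac12h'|df|^2\bigr).
\]
The components of $\nabla^2u$ are $sB$, $\nabla^Ts$, and $s'$. If $e=1$,
then $\eta=1/W_u$, and the first line on the right of \eqref{eq:identity}
is
\[
 \frac{s^2|B|^2}{W_u^2}+\frac{(s')^2+(2+s^2)|\nabla^Ts|^2}{W_u^4}
 =|\II|_\gamma^2+|\nabla\log W_u|_\gamma^2.
\]
If $e^2=1/2$, then
\[
 \vartheta:=-\frac{d\log\eta}{d\log s}=\frac{s^2}{(1+s^2)(2+s^2)}\in[0,1].
\]
This gives the bound for $\nabla\log\eta$. Since
$1-(1-\vartheta)^2\geq\vartheta$, the first line is at least
\[
 \frac{s^2|B|^2}{2W_u^2}+\frac{(s')^2}{2W_u^6}
 +\frac{|\nabla^Ts|^2}{2W_u^4}\geq\frac{|\nabla^2u|^2}{4W_u^6}.\qedhere
\]
\end{proof}

\section{Stretching with optimal weights}\label{sec:stretch}

We now alternate the graph construction with a change of weight. The goal
is Proposition~\ref{prop:stretch}, which produces metrics with a uniform
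Sobolev inequality and almost locally constant weights.

\subsection{The optimal weight}

\begin{lemma}\label{lem:weight}
For $T\in C^\infty(M)$ there is a smooth $\rho>0$ such that
\[
 S(g,\rho\,dV)=T-\log\rho.
\]
If $Q_g\geq T+P$ on $M$, then $\int\rho\,dV\leq\int e^{-P}dV$. If
$S(g,\widetilde\rho\,dV)\geq T+P+E$ for a weight $\widetilde\rho$ and a
function $E\geq0$, then
\begin{equation}\label{eq:weight}
 \int\Bigl(\rho\,|\nabla\log(\rho/\widetilde\rho)|^2+\rho E
 +\bigl(\sqrt\rho-e^{-P/2}\bigr)^2\Bigr)\,dV
 \leq\int(e^{-P}-\rho)\,dV.
\end{equation}
\end{lemma}

\begin{proof}
For $\psi=\sqrt\rho$ the equation reads
$-4\Delta\psi+(R_g-T+2\log\psi)\psi=0$. Small and large positive constants
are sub- and supersolutions, so a solution exists. It satisfies
$Q_g(\psi)=\int(T-\log\rho)\rho$. Compare this with the assumed lower
bound for $Q_g(\psi)$, using \eqref{eq:ground} with the weight
$\widetilde\rho$ for the last assertion. Both estimates then follow from
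\[
 \rho\log(e^{-P}/\rho)\leq2\sqrt\rho\,(e^{-P/2}-\sqrt\rho)
 =e^{-P}-\rho-(\sqrt\rho-e^{-P/2})^2.\qedhere
\]
\end{proof}

We call such a function $\rho$ an \emph{optimal weight} for $(g,T)$.

\subsection{The iteration}

\begin{proposition}\label{prop:stretch}
Let $F=(f_1,\dots,f_n):M\to\R^n$ be smooth, with $F^*g_{\R^n}<g$. Let
$L>0$, let $T_0\in C^\infty(M)$, and let $\mu_0=\rho_0\,dV_g$ be given by
an optimal weight for $(g,T_0)$. There are metrics $g_k$, measures
$\mu_k=\rho_k\,dV_{g_k}$, short maps $F_k:(M,g_k)\to\R^n$, and integers
$j_a=j_a(k)\to\infty$ with $\sum_aj_a=k$ that have the following
properties. Put $D_k:=n-|dF_k|_{g_k}^2\in[0,n]$.
\begin{enumerate}
\item The components of $F_k$ satisfy
$|2^{-j_a/2}f_{k,a}-f_a|\leq5\sqrt L$.
\item We have $\mu_k(M)\leq e^{2n/L}\,2^{k/2}\mu_0(M)$.
\item There are isometric embeddings of $(M,g_k)$ in Euclidean spaces, and
a constant $C_0$ independent of $k$, such that
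\[
 Q_{g_k}(\phi)\geq\frac13\mathcal E(\phi)
 +\frac23\int(T_0-\log\rho_k-C_0D_k)\phi^2\,dV_{g_k}.
\]
\item For even $k$ there are Lipschitz functions $\zeta_k:M\to[0,1]$ with
\[
 \int\bigl(D_k+1-\zeta_k+|\nabla\zeta_k|^2
 +\zeta_k^2|\nabla\log\rho_k|^2\bigr)\,d\mu_k=o(2^{k/2}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1. The construction.}
Start from $g_0=g$, $F_0=F$, and $j_a=0$. At stage $k$ we have $g_k$,
$F_k$, a smooth function $T_k$, and an optimal weight $\rho_k$ for
$(g_k,T_k)$. For each direction $a$ we define a possible next stage. Put
\[
 c_a:=L^{-1/2}2^{-j_a/4},\qquad h_a(s):=c_a\tan(c_as),
\]
and let $u_a$ solve \eqref{eq:graph} on $(M,g_k,\mu_k)$ with $f=f_{k,a}$
and $h=h_a$. Write $W_a$, $\II_a$, and $\gamma_a=g_k+du_a^2$ for the
associated quantities. The \emph{step in direction $a$} increases $j_a$ by
one and makes the replacements
\[
 g_k\mapsto\gamma_a,\qquad
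 f_{k,a}\mapsto\frac{f_{k,a}+u_a}{\sqrt2},\qquad
 T_k\mapsto T_k+\tfrac12|\II_a|^2.
\]
The other components of $F_k$ are unchanged. Let $v_a^2\rho_k$, with
$v_a>0$, be an optimal weight for the new data, and set
\[
 \Delta_a:=\sqrt2\,e^{c_a^2/2}\mu_k(M)-\int v_a^2W_a\,d\mu_k.
\]
The last integral is the total mass of the new measure. For odd $k$ we
take the directions in cyclic order, which ensures $j_a\to\infty$. For
even $k$ we take a direction for which $\Delta_a$ is largest.

A step increases $g_k-F_k^*g_{\R^n}$ by $\frac12(du_a-df_{k,a})^2$. Thus
all the maps $F_k$ are short. Moreover, $g\leq C(g_k-F_k^*g_{\R^n})$ with
$C$ independent of $k$, and hence
\begin{equation}\label{eq:trace}
 \tr_{g_k}g\leq CD_k.
\end{equation}
Since $|u_a-f_{k,a}|<\pi/(2c_a)$, a step changes $2^{-j_a/2}f_{k,a}$ by at
most $\frac\pi4\sqrt L\,2^{-j_a/4}$. Summation proves (1).

\medskip
\noindent\textbf{Step 2. Monotonicity.}
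We have $h_a'=c_a^2+h_a^2$. Proposition~\ref{prop:identity}(1) therefore
gives
\[
 S(\gamma_a,\mu_k)\geq T_k+\tfrac12|\II_a|^2+P+E_a,
\]
where
\[
 P:=-\log\rho_k-\tfrac12c_a^2,\qquad
 E_a:=\tfrac12|\II_a|^2+|\nabla\log W_a|_{\gamma_a}^2+\tfrac12h_a^2.
\]
The density of $\mu_k$ with respect to $\gamma_a$ is $\rho_k/W_a$. Hence
\eqref{eq:weight} reads
\begin{equation}\label{eq:step}
\begin{aligned}
 &\int\Bigl(v_a^2|\nabla\log(v_a^2W_a)|_{\gamma_a}^2+v_a^2E_a
 +(v_a-e^{c_a^2/4})^2\Bigr)W_a\,d\mu_k\\
 &\qquad\leq e^{c_a^2/2}\int W_a\,d\mu_k-\int v_a^2W_a\,d\mu_k.
\end{aligned}
\end{equation}
Abbreviate $f:=f_{k,a}$, and let $N_a$ and $N_f$ be the upward unit
normals of the graphs of $u_a$ and $f$. Testing \eqref{eq:graph} with
$u_a-f$ gives $\int W_a^{-1}\langle du_a,df-du_a\rangle\,d\mu_k\geq0$.
Consequently
\begin{equation}\label{eq:area}
 \int(W_f-W_a)\,d\mu_k\geq\int W_f\bigl(1-\langle N_a,N_f\rangle\bigr)
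 \,d\mu_k\geq\frac12\int|N_a-N_f|^2\,d\mu_k.
\end{equation}
Finally, $\sqrt2-W_f\geq\frac13(1-|df|^2)\geq0$. Together with
\eqref{eq:step} and \eqref{eq:area}, this shows that $\Delta_a\geq0$, and
that the left side of \eqref{eq:step}, the right side of \eqref{eq:area},
and $\frac13\int(1-|df|^2)\,d\mu_k$ are each at most $\Delta_a$.

Let $\ell_k$ be the sum of $c_a^2/2$ over the first $k$ steps. Then
$\ell_k\leq2n/L$, and the nonnegative sequence
$2^{-k/2}e^{-\ell_k}\mu_k(M)$ is nonincreasing. This proves (2). The
decrements of this sequence tend to zero, so our choice of direction gives
\begin{equation}\label{eq:stationary}
 \max_a\Delta_a=o(2^{k/2})\qquad\text{along even }k.
\end{equation}

\medskip
\noindent\textbf{Step 3. The Sobolev term.}
The successive graphs embed $(M,g_k)$ isometrically in $(M,g)\times\R^k$.
At each step, the new second fundamental form is the orthogonal sum of
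$\II_a$ and the pullback of the previous one by a short map. Its squared
norm is therefore at most $2(T_k-T_0)$. Fix an isometric embedding of
$(M,g)$ in a Euclidean space. It contributes a further orthogonal term, of
norm at most $C\tr_{g_k}g$. By \eqref{eq:trace}, the full second
fundamental form $A$ satisfies
\[
 |A|^2\leq2(T_k-T_0)+2C_0D_k.
\]
Since $Q_{g_k}\geq T_k-\log\rho_k$, we obtain
\[
 Q_{g_k}(\phi)\geq\int\bigl(T_0-\log\rho_k-C_0D_k+\tfrac12|A|^2\bigr)\phi^2.
\]
The Gauss equation gives
$Q_{g_k}(\phi)\geq\mathcal E(\phi)-\int|A|^2\phi^2$. Adding twice the
first inequality to the second proves (3).

\medskip
\noindent\textbf{Step 4. The cutoff.}
Let $k$ be even, and let $\mathcal G$ be the Gram matrix of
$du_1,\dots,du_n$ with respect to $g_k$. By Step~2 and
\eqref{eq:stationary}, the integrals of $D_k$ and $|N_a-N_{f_{k,a}}|^2$
against $\mu_k$ are $o(2^{k/2})$. The Gram matrix of $F_k$ differs from
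$I$ by at most $D_k$. Hence $\mu_k\{|\mathcal G-I|>1/4\}=o(2^{k/2})$.
Since $c_a\to0$, inequality \eqref{eq:step} also gives
\begin{equation}\label{eq:small}
 \int\Bigl((v_a-1)^2+|\nabla v_a|_{\gamma_a}^2
 +v_a^2(|\II_a|^2+h_a^2)\Bigr)\,d\mu_k=o(2^{k/2}).
\end{equation}
Fix a Lipschitz function $b:[0,\infty)\to[0,1]$ equal to one on $[0,1/4]$
and zero on $[1/2,\infty)$, and put
\[
 \zeta_k:=b(|\mathcal G-I|)\prod_a\min\{v_a,1\}.
\]
On $\{|\mathcal G-I|\leq1/2\}$, the metrics $\gamma_a$ are uniformly
comparable to $g_k$, and $|\nabla\mathcal G|\leq C_n\sum_a|\II_a|$. The
graph equation reads
\[
 W_a^{-1}\langle\nabla\log\rho_k,\nabla u_a\rangle
 =h_a-\tr_{\gamma_a}\II_a.
\]
The vectors $\nabla u_a$ are uniformly independent on this set, so
$|\nabla\log\rho_k|\leq C_n\sum_a(|h_a|+|\II_a|)$ there. Assertion (4) now
follows from \eqref{eq:small} and (2).
\end{proof}

\section{The volume inequality}\label{sec:volume}

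In this section we prove a local inequality, which is also the source of
the later applications. We then pass to large covers to obtain
Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:local}
Let $\Omega\subset M$ be open, and suppose that $Q_g\geq P$ on $\Omega$.
Let $L>36$, and let $F:M\to\R^n$ be a short map such that
$F(\partial\Omega)$ does not meet $(-L,L)^n$. If $d$ is the degree of
$F|_\Omega$ over this cube, then
\begin{equation}\label{eq:local}
 \int_\Omega e^{-P}\,dV_g\geq|d|\,e^{-2n/L}\bigl(2L-12\sqrt L\bigr)^n.
\end{equation}
\end{theorem}

\begin{proof}
Suppose that \eqref{eq:local} fails. After multiplying $F$ and $L$ by a
constant slightly less than one, we may assume that $F^*g_{\R^n}<g$.

\medskip
\noindent\textbf{Step 1. Localize and stretch.}
Put $\Omega':=\Omega\cap F^{-1}((1-L,L-1)^n)$, so that
$\overline{\Omega'}\subset\Omega$. Choose a smooth function $\alpha$ equal
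to $0$ on $\overline{\Omega'}$ and to $\pi/2$ outside a compact subset of
$\Omega$. The identity
\[
 Q_g(\phi)=Q_g(\phi\cos\alpha)+Q_g(\phi\sin\alpha)
 -4\int|\nabla\alpha|^2\phi^2
\]
shows that $Q_g\geq\widetilde P$ on $M$ for a continuous function
$\widetilde P$ that equals $P$ on $\overline{\Omega'}$. Let $U\geq0$ be a
smooth function with zero set $\overline{\Omega'}$. Multiplying $U$ by a
large constant, we can arrange that $\int_Me^{-\widetilde P-U}$ is still
less than the right side of \eqref{eq:local}.

Apply Proposition~\ref{prop:stretch} with $T_0:=-U$, and set
\[
 \mathcal B_k:=\prod_a\bigl(-2^{j_a/2}L',\,2^{j_a/2}L'\bigr),
 \qquad L':=L-6\sqrt L.
\]
By Lemma~\ref{lem:weight} and part (2) of the proposition, there is
$\epsilon\in(0,1/4)$ such that
\begin{equation}\label{eq:deficit}
 \mu_k(M)\leq(1-3\epsilon)|d|\,|\mathcal B_k|\qquad\text{for all }k.
\end{equation}
By part (1), the distance from $F_k(\partial\Omega')$ to $\mathcal B_k$
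tends to infinity, and $F_k|_{\Omega'}$ has degree $d$ over
$\mathcal B_k$.

From now on $k$ is even and large, and we omit it from the notation. Thus
$g,F,\rho,\mu,D,\zeta,\mathcal B$ refer to stage $k$. We redefine
$P:=-\log\rho-C_0D$, so that part (3) becomes
\begin{equation}\label{eq:coercive}
 Q_g(\phi)\geq\frac13\mathcal E(\phi)+\frac23\int(P-U)\phi^2\,dV.
\end{equation}
We will choose constants $\kappa_0,m_0,\kappa_\infty,\delta,\theta$, in
this order and independently of $k$.

\medskip
\noindent\textbf{Step 2. Separate the large and small weights.}
For $0<\tau<\epsilon$, there is an interval of length $\tau$ in
$[1-2\epsilon,1-\epsilon]$ whose preimage under $\rho$ has $\mu$-measure
at most $3\tau\mu(M)/\epsilon$. Let $\chi$ be $\zeta$ times the function
of $\rho$ that rises linearly from $0$ to $1$ across this interval. If
$\tau\to0$ sufficiently slowly with $k$, part (4) gives
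\begin{equation}\label{eq:chi}
 \int\bigl(\chi(1-\chi)+|\nabla\chi|^2\bigr)\,dV=o(|\mathcal B|).
\end{equation}
Here we used $dV\leq2\,d\mu$ on the support of $\chi$. By
\eqref{eq:deficit},
\begin{equation}\label{eq:thick}
 \Vol\{\chi>0\}\leq\frac{\mu(M)}{1-2\epsilon}
 \leq(1-\epsilon)|d|\,|\mathcal B|.
\end{equation}

Solve $-\Delta p+p=\chi$. Comparison of energies gives
$\int(p-\chi)^2\leq\int|\nabla\chi|^2=o(|\mathcal B|)$. For
$0<\delta<1/2$, define two cutoffs by linear interpolation in $\log p$:
\[
 \beta=\begin{cases}1,&p\leq\delta^3,\\0,&p\geq\delta^2,\end{cases}
 \qquad
 \beta_1=\begin{cases}1,&p\leq\delta^2,\\0,&p\geq\delta.\end{cases}
\]
Either $p\equiv0$, or $p>0$ and $\Delta\log p+|\nabla\log p|^2\leq1$.
Testing the last inequality with $\phi^2$, we obtain in both cases
\begin{equation}\label{eq:hardy}
 \int\bigl(|\nabla\beta|^2+|\nabla\beta_1|^2\bigr)\phi^2
 \leq\frac1{(\log\delta)^2}\int\bigl(4|\nabla\phi|^2+2\phi^2\bigr).
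\end{equation}

Let $Z$ be the open complement of the two disjoint closed sets
\[
 M_-:=\{p\leq\delta^3/2,\ P\geq\epsilon/2\},\qquad
 M_+:=\{p\geq1/2,\ \chi\geq1/2\}.
\]
Both cutoffs equal one near $M_-$ and zero near $M_+$. We claim that
\begin{equation}\label{eq:Z}
 \Vol(Z)=o(|\mathcal B|).
\end{equation}
The sets $\{\delta^3/4<\chi<3/4\}$ and $\{|p-\chi|>\delta^3/4\}$ have
volume $o(|\mathcal B|)$ by \eqref{eq:chi}. At every other point of $Z$ we
have $\chi\leq\delta^3/4$ and $P<\epsilon/2$, so $\rho\geq e^{-1-nC_0}$.
At such a point, either $C_0D>\epsilon/2$, or $\rho>1-\epsilon$ and hence
$\zeta=\chi\leq1/2$. Part (4) now proves \eqref{eq:Z}.

\medskip
\noindent\textbf{Step 3. Choose a point of the box.}
For $0<\kappa_0<1$ and $y\in\mathcal B$, put
$\Omega_y:=\Omega'\cap\{|F-y|<3/\kappa_0\}$. For large $k$, its closure
lies in $\Omega'$. There is $m_0$, depending only on
$n,d,\epsilon,\kappa_0$, such that for any $\theta>0$ and all sufficiently
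large $k$ some regular value $y\in\mathcal B$ of $F$ satisfies
\begin{gather}
 \#\bigl(F^{-1}(y)\cap M_+\bigr)<|d|,\qquad \mu(\Omega_y)\leq m_0,
 \label{eq:y1}\\
 \Vol\bigl(Z\cap\{|F-y|<s\}\bigr)\leq\theta s^n\quad\text{for all }s>0.
 \label{eq:y2}
\end{gather}
Indeed, by \eqref{eq:thick} and the area formula, the first condition
holds on a subset of $\mathcal B$ of measure at least
$\epsilon|\mathcal B|$. By Fubini's theorem and \eqref{eq:deficit}, the
second fails on a set of measure at most $\epsilon|\mathcal B|/2$ if $m_0$
is large. By \eqref{eq:Z} and the Hardy--Littlewood maximal inequality,
the third fails on a set of measure $o(|\mathcal B|)$.

Take $\theta$ smaller than the volume of the Euclidean unit ball. Since
$Z$ is open and $F$ is short, \eqref{eq:y2} implies that $F^{-1}(y)$ does
not meet $Z$. On $\Omega_y$ define
\[
 G:=\Bigl(\sin\vartheta\,\frac{F-y}{|F-y|},\ \cos\vartheta\Bigr),\qquad
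 \vartheta:=\pi\beta\,(1-\kappa_0|F-y|)_+,
\]
and set $G:=o:=(0,1)$ elsewhere. Near $F^{-1}(y)$ the function $\beta$ is
locally equal to $0$ or $1$, so $G:M\to S^n$ is Lipschitz. The preimage of
$-o$ is $\Omega'\cap F^{-1}(y)\cap M_-$. Up to sign, $\deg G$ is therefore
$d$ minus the signed number of points of $\Omega'\cap F^{-1}(y)\cap M_+$.
By \eqref{eq:y1}, it is nonzero. On $M_-\cap\Omega_y$ we have
$\sin\vartheta\leq\pi\kappa_0|F-y|$, and on $M_+$ we have $G=o$. Hence
\begin{equation}\label{eq:dG}
 |dG|^2\leq C_n\bigl(|\nabla\beta|^2+\kappa_0^2+|F-y|^{-2}\one_Z\bigr).
\end{equation}

\medskip
\noindent\textbf{Step 4. Apply the obstruction.}
For $\kappa_\infty>1$ and a small $\tau'>0$, put
$\kappa:=\max\{\kappa_1,\kappa_2\}$, where
\[
 \kappa_1:=\kappa_0^{\beta_1}\kappa_\infty^{1-\beta_1},\qquad
 \kappa_2:=\frac2{\tau'+(3/\kappa_0-|F-y|)\one_{\Omega_y}}.
\]
These functions are Lipschitz, and $|\nabla\log\kappa_2|\leq\kappa_2/2$.
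Thus
\[
 2\kappa^2-2|\nabla\log\kappa|^2
 \geq\kappa^2-2\log^2(\kappa_\infty/\kappa_0)|\nabla\beta_1|^2.
\]
We have $\kappa=\kappa_0$ on $\{G\neq o\}$ and $\kappa\geq\kappa_\infty$ on
$M_+$. Choose $\tau'$, depending on $k$, so that
$\kappa^2+\frac23(P-U)\geq1$ outside $\Omega_y$. Since $U=0$ on
$\Omega_y$, inspection of $M_-$, $M_+$, and $Z$ gives
\[
 \kappa^2+\frac23(P-U)\geq\frac\epsilon3
 -\kappa_\infty^2\one_{Z\cap\Omega_y}-b,\qquad
 b:=(1-P-\kappa_\infty^2)_+\one_{\Omega_y}.
\]
Also $\one_{Z\cap\Omega_y}\leq9\kappa_0^{-2}|F-y|^{-2}\one_Z$. By
\eqref{eq:coercive} and \eqref{eq:dG}, the form \eqref{eq:obstruction} is
at least
\[
 \frac13\mathcal E(\phi)+\int\Bigl(\frac\epsilon3-C_n\kappa_0^2-b
 -C_1\bigl(|\nabla\beta|^2+|\nabla\beta_1|^2
 +|F-y|^{-2}\one_Z\bigr)\Bigr)\phi^2,
\]
where $C_1$ depends only on $n,\kappa_0,\kappa_\infty$.

Choose $\kappa_0$ with $C_n\kappa_0^2\leq\epsilon/12$. This fixes $m_0$.
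By \eqref{eq:y1},
\[
 \int b^{n/2}\leq C_ne^{-\kappa_\infty^2}\int_{\Omega_y}e^{-P}
 \leq C_ne^{nC_0-\kappa_\infty^2}m_0.
\]
By Lemma~\ref{lem:weak}, we can choose $\kappa_\infty$ so that
$\int b\phi^2\leq\mathcal E(\phi)/12$. Next choose $\delta$ so that, by
\eqref{eq:hardy}, the two cutoff terms contribute at most
$\frac1{12}(\mathcal E(\phi)+\epsilon\int\phi^2)$. Finally, by
\eqref{eq:y2} and Lemma~\ref{lem:weak}, the last term contributes at most
$\mathcal E(\phi)/12$ when $\theta$ is small. For large $k$ the form
\eqref{eq:obstruction} is then positive definite. This contradicts
Lemma~\ref{lem:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d:=\deg F$. We show that, for every smooth positive measure $\mu$,
\begin{equation}\label{eq:weighted-main}
 \int_Me^{-tS(g,\mu)}\,dV_g\geq|d|\Vol(\T).
\end{equation}
Rescaling both metrics reduces this to $t=1$. Given $L$, choose a finite
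cover $\T'$ of $\T$ whose injectivity radius is much larger than $L$.
There is a short map $\T'\to\R^n$ that is the identity on an embedded copy
of $[-L,L]^n$. Pull the cover back to $M$, and let $\Omega$ be the
preimage of that copy of the open cube. Apply Theorem~\ref{thm:local} on
each component of the cover, with $P$ the lift of $S(g,\mu)$, and add the
results. The cube meets $(2L+O(1))^n/\Vol(\T)$ fundamental domains, so
\[
 \frac{(2L+O(1))^n}{\Vol(\T)}\int_Me^{-S(g,\mu)}\,dV_g
 \geq|d|\,e^{-2n/L}(2L-12\sqrt L)^n.
\]
Letting $L\to\infty$ proves \eqref{eq:weighted-main}, and $\mu=dV_g$ gives
\eqref{eq:main}.

Suppose that equality holds in \eqref{eq:main} for some $t>0$. Then
$d\neq0$. Take $\mu=e^{s\phi}dV_g$ in \eqref{eq:weighted-main} and
differentiate at $s=0$. This gives $\int e^{-tR_g}\Delta\phi\,dV_g=0$ for
every $\phi$, so $R_g$ is constant. The constant is not positive, by
\eqref{eq:main} for large $t$. It is not negative, because
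$\Vol(M)\geq|d|\Vol(\T)$. Hence $R_g=0$ and $\Vol(M)=|d|\Vol(\T)$. The
short map $F$ then has Jacobian of absolute value one everywhere, so it is
a Riemannian covering. The converse is clear.
\end{proof}

\section{The enclosed volume}\label{sec:enclosed}

We apply Theorem~\ref{thm:local} after blowing up the metric about a point
of the target, and then average over that point. For $F=(f_1,\dots,f_n)$,
write $F^*dy:=df_1\wedge\dots\wedge df_n$.

\begin{proposition}\label{prop:enclosed}
Suppose that $P$ is continuous and
$S(g,\rho\,dV)\geq P+\theta|\nabla\log\rho|^2$, where $0<\theta\leq1$. Let
$\Phi=(f_0,F):M\to\R^{n+1}$ be smooth, with $f_0\geq0$ and $|df_a|\leq1$
for $0\leq a\leq n$. Then
\[
 \left|\int_Mf_0\,F^*dy\right|
 \leq\int_{\{y_0>0\}}|\wind(\Phi,y)|\,dy
 \leq C(n,\theta)\int_M\int_0^{f_0}e^{-Ps^2}\,ds\,dV_g.
\]
\end{proposition}

\begin{proof}
For almost every $y=(y_0,y')$, the winding number is, up to a fixed sign,
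the signed number of points with $F=y'$ and $f_0>y_0$. The first
inequality follows from the area formula.

Fix $y\notin\Phi(M)$ with $y_0>0$, and put
\[
 (G_0,G'):=\frac{\Phi-y}{|\Phi-y|},\qquad b:=98\sqrt n,\qquad
 \sigma:=\frac{b\sqrt{n+1}}{|\Phi-y|}.
\]
Then $bG'$ is short for $g_*:=\sigma^2g$, and
$|\nabla\log\sigma|\leq\sigma$. For $\psi:=\sigma^{(n-2)/2}\phi$, the
conformal change formula and integration by parts give
\[
 Q_{g_*}(\phi)=Q_g(\psi)+\int\bigl(
 4\psi\langle\nabla\psi,\nabla\log\sigma\rangle
 -(n-2)|\nabla\log\sigma|^2\psi^2\bigr)\,dV_g.
\]
By \eqref{eq:ground}, the hypothesis implies
$Q_g(\psi)\geq\int(P\psi^2+2\theta|\nabla\psi|^2)$. Therefore
\[
 Q_{g_*}\geq P\sigma^{-2}-n-2/\theta\qquad\text{on }M.
\]
Let $\Omega_y:=\{G_0>0,\ bG'\in(-49,49)^n\}$. On its closure,
$G_0\geq1/2$. Hence $bG'$ maps $\partial\Omega_y$ to the boundary of the
cube and has degree $\pm\wind(\Phi,y)$ on $\Omega_y$.
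Theorem~\ref{thm:local} with $L=49$ gives
\[
 |\wind(\Phi,y)|\leq C(n,\theta)\int_{\Omega_y}
 \sigma^ne^{-P/\sigma^2}\,dV_g.
\]
On $\Omega_y$ we have $|\Phi-y|\leq2(f_0-y_0)$, so $1/\sigma\leq f_0$.
Integrate in $y$, using polar coordinates about $\Phi(x)$ for each fixed
$x\in M$ and the radial variable $s=1/\sigma$. The factor $\sigma^n$
cancels the polar Jacobian, and the second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enclosed}]
Translate $\Phi$ so that $f_0>0$. The winding number then vanishes for
$y_0\leq0$. Apply Proposition~\ref{prop:enclosed} with $\rho=1$,
$\theta=1$, and $P=R_g$, and use
$\int_0^\infty e^{-Ps^2}ds=\frac{\sqrt\pi}2P^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zero}]
By Wenger's compactness theorem \cite{Wenger}, every subsequence has a
further subsequence that embeds isometrically in a complete metric space
and converges there, in the flat distance, to an integral current $T$.
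Adding a constant to $f_0$ does not change $\int_{M_i}f_0\,F^*dy$. Hence
Proposition~\ref{prop:enclosed} and smooth approximation give, for
Lipschitz functions on the ambient space,
\[
 \left|\int_{M_i}f_0\,df_1\wedge\dots\wedge df_n\right|
 \leq C_n\prod_{a=0}^n\operatorname{Lip}(f_a)
 \int_{M_i}R_{g_i}^{-1/2}\,dV_{g_i}\longrightarrow0.
\]
Thus $T=0$.
\end{proof}

\section{Charts and compactness}\label{sec:charts}

Throughout this section, $R_g\geq-K$ and $\Vol(M,g)\leq V$. Integrals of
functions are taken against $dV_g$ unless another measure is displayed. We
approximate Lipschitz functions by graph functions.
Proposition~\ref{prop:enclosed} then shows that the region where their
Hessians are large contributes little to the integrals in
\eqref{eq:atlas}.

\subsection{The scalar potential}

Let $f$ be smooth with $|df|\leq1$, and let $\lambda\geq1$. Let $u$ solve
\eqref{eq:graph} with $\mu=dV_g$ and $h(s)=\lambda s$. Let $\gamma$ and
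$\eta$ be as in Proposition~\ref{prop:identity}(2), and put
\[
 q:=R_g+K+\tfrac18W_u^{-6}|\nabla^2u|^2\geq0.
\]
That proposition gives
\begin{equation}\label{eq:gain}
 S(\gamma,dV_g)\geq q-\lambda-K+\tfrac18|\nabla\log\eta|_\gamma^2.
\end{equation}
Let $\mathcal L$ be the weighted Laplacian of $(\gamma,dV_g)$. For
$\Lambda>0$, define $w=w_\Lambda$ by
\[
 -\mathcal Lw+\tfrac18qw=\Lambda(1-w).
\]
Then $0<w\leq1$. Testing the equation and its $\Lambda$-derivative with
$w$ yields
\begin{equation}\label{eq:w}
 \int\bigl(|\nabla w|_\gamma^2+\tfrac18qw^2\bigr)=\Lambda\int w(1-w),
 \qquad \Lambda\frac d{d\Lambda}\int w=\int w(1-w).
\end{equation}

\begin{lemma}\label{lem:thin}
For $\epsilon>0$ there is $\iota=\iota(n,V,\epsilon)>0$ with the following
property. Suppose that $\Lambda\geq16(\lambda+K)$ and that
$\chi:M\to[0,1]$ is a Lipschitz function with
\[
 \int\bigl(\chi w+\Lambda^{-1}|\nabla\chi|^2\bigr)\leq\iota.
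\]
Then $|\int\chi\,F^*dy|\leq\epsilon$ for every smooth $F:M\to\R^n$ whose
components are short.
\end{lemma}

\begin{proof}
By approximation we may assume that $\chi$ is smooth. Solve
$-\mathcal Lp+\Lambda p=\Lambda\chi$. Then $0\leq p\leq1$, and comparison
of energies gives
\begin{equation}\label{eq:p}
 \int\bigl(\Lambda^{-1}|\nabla p|_\gamma^2+(p-\chi)^2\bigr)\leq\iota.
\end{equation}
Put $\psi:=2+w-w^2/4-p^2/2$ and $\mu:=\psi^2dV_g$. We have
$1\leq4/\psi\leq3$ and
\[
 -\mathcal L\psi=(1-\tfrac w2)\bigl(\Lambda(1-w)-\tfrac18qw\bigr)
 +\tfrac12|\nabla w|_\gamma^2+|\nabla p|_\gamma^2+\Lambda p(p-\chi).
\]
By \eqref{eq:reweight} and \eqref{eq:gain},
\[
 S(\gamma,\mu)\geq P+\tfrac18|\nabla\log\eta|_\gamma^2
 +\tfrac12|\nabla w|_\gamma^2+|\nabla p|_\gamma^2,
\]
where $P:=\Lambda\bigl(\frac12(1-w)-3|p-\chi|-\frac1{16}\bigr)$. Note that
$P\geq-4\Lambda$ everywhere, and that $P\geq\Lambda/8$ outside
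\[
 Z:=\{w>1/2\}\cup\{|p-\chi|>1/48\}.
\]

For $k\geq1$ put $\ell:=k\Lambda^{-1/2}$. Let $z$ solve \eqref{eq:graph}
on $(M,\gamma,\mu)$ with $f=\ell p$ and $h(s)=s/\ell^2$. Then
$0\leq z\leq\ell$. The minimizing property of $z$ and \eqref{eq:p} give
\begin{equation}\label{eq:z}
 \int\bigl(W_z-1+(z/\ell-\chi)^2\bigr)\leq Ck^2\iota.
\end{equation}
Put $\widehat\gamma:=\gamma+dz^2$. The density of $\mu$ with respect to
$\widehat\gamma$ is $\widehat\rho=\eta\psi^2/W_z$. In
Proposition~\ref{prop:identity}(1), the negative term is
$\frac12|\nabla p|_\gamma^2$. Hence, for a numerical constant $\theta>0$,
\[
 S(\widehat\gamma,\mu)\geq P
 +\theta|\nabla\log\widehat\rho|_{\widehat\gamma}^2.
\]
The function $z$ and the components of $F$ are short for $\widehat\gamma$,
and $dV_{\widehat\gamma}\leq2W_z\,dV_g$. Proposition~\ref{prop:enclosed}
therefore gives
\[
 \left|\int\frac z\ell\,F^*dy\right|
 \leq\frac{C_n}k\int W_z+C_ne^{4k^2}\int_Z\frac z\ell\,W_z.
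\]
The last integral is at most
\[
 \int\bigl(W_z-1+|z/\ell-\chi|+2\chi w+48^2(p-\chi)^2\bigr).
\]
By \eqref{eq:p} and \eqref{eq:z}, for $\iota\leq1$ we conclude that
\[
 \left|\int\chi\,F^*dy\right|\leq\frac{C_nV}k+C(n,V,k)\sqrt\iota.
\]
Choose first $k$ and then $\iota$.
\end{proof}

\subsection{Construction of the charts}

\begin{proposition}\label{prop:chart}
For $B,\epsilon>0$ there is $C=C(n,K,V,B,\epsilon)$ with the following
property. Let $\chi:M\to[0,1]$ be Lipschitz with
$\|\nabla\chi\|_{L^2}\leq B$, and let $f_1,\dots,f_n:M\to[-1,1]$ be short.
Then there is a chart $(U,x,\varphi)$ of size $C$ such that
\[
 \left|\int_M\chi(1-\varphi)\,F^*dy\right|\leq7\epsilon.
\]
\end{proposition}

\begin{proof}
Let $\iota$ be given by Lemma~\ref{lem:thin} for $\epsilon/n$, and let
$\iota'$ be a small dimensional multiple of $\iota$. Let
$\lambda\geq\lambda_0:=1+B^2+B^2/\iota'$, to be chosen below. For each
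$f_a$, construct $u_a$, $q_a$, and $w_a$ as in the preceding subsection,
using common values of $\lambda$ and $\Lambda$. By the second identity in
\eqref{eq:w}, there is $\Lambda$ such that
\[
 1\leq\frac\Lambda{16(\lambda+K)}\leq e^{nV/\iota'},\qquad
 \sum_a\int w_a(1-w_a)\leq\iota'.
\]
The first identity then gives
\begin{equation}\label{eq:hessian}
 \sum_a\int\bigl(|\nabla w_a|^2+q_aw_a^2\bigr)\leq8\Lambda\iota'.
\end{equation}
Lemma~\ref{lem:thin}, for the potential $w_a$, applies to
$\chi(1-w_a)\prod_{b<a}w_b$. Summing over $a$ and writing
$w:=\prod_aw_a$, we obtain
\begin{equation}\label{eq:part1}
 \left|\int\chi(1-w)\,F^*dy\right|\leq\epsilon.
\end{equation}

Put $u:=(u_1,\dots,u_n)$, and let $J$ be its Jacobian. The minimizing
property gives $\int|du|\leq2nV$. Set $b:=2nV/\epsilon$ and
$\delta:=\epsilon/(2V)$. Let $\zeta_1$ be a Lipschitz cutoff in $|du|$
that equals one for $|du|\leq b$ and zero for $|du|\geq2b$. Let $\zeta_2$
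be a Lipschitz cutoff in $|J|$ that equals zero for $|J|\leq\delta$ and
one for $|J|\geq2\delta$. Define
\[
 \varphi_0:=w\zeta_1\zeta_2,\qquad \xi:=\chi w\zeta_1(1-\zeta_2).
\]
Since $\Vol\{\zeta_1<1\}\leq\epsilon$,
\begin{equation}\label{eq:part2}
 \left|\int\chi w(1-\zeta_1)\,F^*dy\right|\leq\epsilon.
\end{equation}
By \eqref{eq:hessian} and the upper bound for $\Lambda$,
\begin{equation}\label{eq:energy}
 \int\Bigl(|\nabla\xi|^2+|\nabla\varphi_0|^2
 +\varphi_0^2\bigl(|\nabla^2u|^2+|R_g|\bigr)\Bigr)\leq C_1\lambda,
\end{equation}
where $C_1=C_1(n,K,V,\epsilon)$ does not depend on $\lambda$. We have
$|\int\xi\,u^*dy|\leq2\delta V=\epsilon$. Replace $f_a$ by $u_a$ one
factor at a time and integrate by parts. Since $|du|\leq2b$ on the support
of $\xi$, this gives
\[
 \left|\int\xi\,(F^*dy-u^*dy)\right|
 \leq C(n,b)\,\|\nabla\xi\|_{L^2}\|u-F\|_{L^2}
 \leq C_2\sqrt\lambda\,\|u-F\|_{L^2},
\]
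with $C_2$ independent of $\lambda$.

To choose $\lambda$, let $m(\lambda)\in[0,2nV]$ be the sum of the minima
of the $n$ functionals in Lemma~\ref{lem:graph}. Using the minimizers for
$\lambda$ as competitors for $\lambda/2$ gives
\[
 m(\lambda)-m(\lambda/2)\geq\tfrac14\lambda\|u-F\|_{L^2}^2.
\]
Thus some $\lambda=2^j\lambda_0$, with
$1\leq j\leq1+8nVC_2^2/\epsilon^2$, satisfies
$C_2\sqrt\lambda\|u-F\|_{L^2}\leq\epsilon$. For this value,
$|\int\xi\,F^*dy|\leq2\epsilon$. Together with \eqref{eq:part1} and
\eqref{eq:part2}, this yields
\begin{equation}\label{eq:part3}
 \left|\int\chi(1-\varphi_0)\,F^*dy\right|\leq4\epsilon.
\end{equation}

It remains to bound the number of sheets. From now on, constants depend on
$n,K,V,B,\epsilon$. Near the support of $\varphi_0$, the map $u$ is a
local diffeomorphism. The matrix $g^{ab}=\langle du_a,du_b\rangle$ is
uniformly bounded and positive there, and
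$|\partial g|\leq C|\nabla^2u|$. Define
\[
 N(y):=\Bigl(\sum_{u(p)=y}\varphi_0(p)^2\Bigr)^{1/2}.
\]
This is a compactly supported Lipschitz function on $\R^n$. By
\eqref{eq:energy} and the area formula, $\|N\|_{W^{1,2}}\leq C$. The
Euclidean Sobolev inequality gives
$\int_{\{N>r\}}N^2\,dy\leq Cr^{-4/(n-2)}$ for $r>0$. Set $x:=u$ and
\[
 U:=\{\varphi_0>\delta,\ N\circ u<3r\},\qquad
 \varphi:=(\varphi_0-2\delta)_+\min\bigl\{1,(2-N\circ u/r)_+\bigr\}.
\]
The map $x$ is at most $9r^2/\delta^2$-to-one on $U$, and $|x|\leq\sqrt n$.
This multiplicity bound, \eqref{eq:energy}, and the bound for $\nabla N$
show that $(U,x,\varphi)$ is a chart of size $C(r)$. Moreover,
\[
 \int(\varphi_0-\varphi)\leq2\delta V
 +\frac C\delta\int_{\{N>r\}}N^2\,dy\leq3\epsilon
\]
for a sufficiently large fixed $r$. Combining this with \eqref{eq:part3}
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:atlas}]
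We add charts one at a time. Let $\varrho$ be the product of the factors
$1-\varphi_\alpha$ chosen so far, starting with $\varrho=1$. Suppose that
\eqref{eq:atlas} fails for some $f_0,\dots,f_n$. By approximation, we may
assume that $f_1,\dots,f_n$ are smooth. One of the functions
$\chi:=\varrho\,(f_0)_\pm$ satisfies $|\int\chi\,F^*dy|>\epsilon/2$, and
$\|\nabla\chi\|_{L^2}$ is bounded in terms of $\epsilon$ and the charts
already chosen. Proposition~\ref{prop:chart}, applied with $\epsilon/28$,
gives a further chart of controlled size such that
\[
 \int\varrho\varphi\geq\left|\int\chi\varphi\,F^*dy\right|>\frac\epsilon4.
\]
Adding this chart decreases $\int\varrho$ by more than $\epsilon/4$. The
process therefore stops after at most $4V/\epsilon$ steps, and all the
sizes are bounded in terms of $n,K,V,\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
Pass to a subsequence with a constant number of charts, and fix an integer
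$\mathsf Q\geq C$. For each chart, assign to $y\in\R^n$ the unordered
collection of vectors $\varphi(p)\,(1,(g_{ab}(p)))$ with $x(p)=y$,
completed by zeros to a $\mathsf Q$-tuple. Since $\varphi$ has compact
support in $U$, this $\mathsf Q$-valued function is locally given by
$\mathsf Q$ Lipschitz functions. It vanishes outside $B_C$. By the
definition of a chart and the area formula, it is bounded in $L^\infty$
and $W^{1,2}$ independently of $i$. The compactness theorem for
$\mathsf Q$-valued Sobolev functions \cite[Proposition~2.11]{DLS} gives a
subsequence converging in $L^2$ to a limit in $W^{1,2}$. The uniform bound
improves the convergence to $L^p$ for every $p<\infty$.
\end{proof}

\end{document}
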